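\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ad}{\mathrm{ad}}

\title[Non-ordinary and superspecial fibers]{On the number of non-ordinary and superspecial fibers of a family modulo large primes}
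\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the number of distinct non-ordinary fibers in the generically ordinary reductions of an arbitrary one-parameter family of smooth projective varieties over a number field. We also show that an $n$-dimensional subvariety of $\mathcal A_g$ has $o(p^n)$ superspecial points modulo $p$ unless it is totally geodesic.
\end{abstract}

\maketitle

\section*{Introduction}

The Legendre family has exactly $(p-1)/2$ supersingular fibers in characteristic $p>2$. The proof has two parts: Deuring's Hasse polynomial has degree $(p-1)/2$, and by Igusa \cite{Ig} its roots are simple. The first part generalizes readily and leads to mass formulas, in which the non-ordinary fibers are counted with multiplicities. The second part rests on a Picard--Fuchs equation of order two, and it extends to families governed by such equations (see \cite{BW}, \cite{BM}). For an equation of higher order multiple roots occur. Ogus \cite{Og} bounded their multiplicities for Calabi--Yau families under a nondegeneracy hypothesis. Cavalieri and Pries \cite{CP} studied the growth in $p$ of the number of non-ordinary curves in one-dimensional families, and proved mass formulas for families of cyclic covers. This leaves the general problem: does the number of \emph{distinct} non-ordinary fibers of a family grow linearly in $p$, and at what rate?

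We solve this problem for all families, in every weight and with no condition on the monodromy group. Let $C$ be a smooth geometrically connected curve over a number field $K$, let $f:Y\to C$ be smooth and projective, and fix $w\geq 0$. For a prime $\fp$ of $K$ of large residue characteristic $p$, call a geometric fiber of the reduction \emph{ordinary} if the Hodge and conjugate filtrations on its $H^w_{dR}$ are opposite. By \cite{Ma} this means that the Newton and Hodge polygons agree in degree $w$. Let $N_\fp$ be the number of points of $C(\overline{\mathbb F}_p)$ with non-ordinary fiber. It is infinite unless the generic fiber of the reduction is ordinary, in which case we call $\fp$ \emph{generically ordinary}.

\begin{theorem}\label{main}
There is a rational number $c\geq 0$, given by Definition \ref{constant}, such that
$$N_\fp=c\,p+o(p)$$
as $\fp$ runs through the generically ordinary primes. One has $c>0$ if and only if $R^wf_*\mathbb Q$ has infinite monodromy. In particular $N_\fp\geq (c-o(1))p$ along all primes.
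\end{theorem}

The number $c$ is the degree of the automorphic line bundle attached to the sum of those fundamental weights of the monodromy group which are characters of the Hodge parabolic. The proof regards the conjugate filtration as a horizontal section of a flag bundle defined in characteristic zero. Its degree is computed from the divided Frobenius, which turns graded pieces of the Hodge filtration into horizontal objects of $p$ times the degree, as in \cite{SXZ}. Its tangencies with the Schubert divisor are controlled by auxiliary sections, following the method of Stepanov \cite{St}. The use of that method together with a differential equation goes back at least to Heath-Brown \cite{HB}. We obtain no rate for the error term, and we do not decide which primes are generically ordinary.

There are two applications, the first of the theorem and the second of the method.

\begin{proposition}\label{two}
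Let $E$ and $E'$ be non-isotrivial elliptic schemes over $C$ whose geometric generic fibers are not isogenous. Then modulo $\fp$ they are simultaneously supersingular at only $o(p)$ points.
\end{proposition}

The moduli space $\mathcal A_g$ has about a constant times $p^{\dim \mathcal A_g}$ superspecial points in characteristic $p$, by the mass formula (see \cite{Ek}). Such abundance forces a subvariety to be totally geodesic.

\begin{theorem}\label{superspecial}
Let $S$ be a geometrically irreducible variety of dimension $n\geq 1$ over $K$, and let $A\to S$ be a principally polarized abelian scheme whose moduli map $S\to\mathcal A_g$ is quasi-finite. If the closure of the image is not totally geodesic, then the reduction of $S$ modulo $\fp$ has $o(p^n)$ geometric points with superspecial fiber, as $\fp$ runs through all primes.
\end{theorem}

Throughout, finitely many objects over $K$ are tacitly spread out over $\sO_K[1/N]$, and their reductions are taken over $\overline{\mathbb F}_p$ and denoted by the same letters. ``For large $\fp$'' means outside a finite set depending on these objects. The letter $F$ denotes the absolute Frobenius or a local lifting of it.

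\section{The monodromy algebra and its two filtrations}

Removing finitely many points from $C$ changes $N_\fp$ by $O(1)$, and a finite \'etale cover of degree $e$ multiplies it by $e$. We may also enlarge $K$. So we assume that $f$ extends to a semistable family over the smooth compactification $X$ of $C$, and that the Zariski closure $G$ of the monodromy group is connected. For the original family, $c$ is the constant defined below divided by the degree of the cover.

\subsection{Characteristic zero}
Let $(H,\Fil,\nabla)$ be the logarithmic de Rham bundle of degree $w$ on $X$. Its residues are nilpotent. We use Deligne's theorem of the fixed part, and his theorem that $G$ is semisimple (\S4.1--4.2 of \cite{De}).

Over $C$, let $\fg\subset \End(H)$ be the annihilator of all horizontal tensors, that is, of the horizontal sections of all $H^{\otimes a}\otimes H^{\vee\otimes b}$. Its fibers are the Lie algebra of $G$. Let $\fz=\End(H)^{\nabla}\otimes\sO$ be its centralizer. The orthogonal projectors onto $\fg$ and $\fz$ for the trace form are horizontal, so they extend to $X$. Thus $\fg$, $\fz$ and $\fn=\fg\oplus\fz$ extend to direct summands of $\End(H)$ on $X$. The Killing form of $\fg$ is horizontal, hence nondegenerate on all of $X$, and so every fiber of $\fg$ is semisimple.

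By the theorem of the fixed part, $\fg$ and $\fz$ are subvariations of Hodge structure, and $\Fil$ is constant on the trivial bundle $\fz$. At a complex point of $C$, the operator acting by $j$ on $H^{j,w-j}$ normalizes $\fg$. It therefore lies in $\fn$. Hence the section $\bar t$ of $\Gr^0_{\Fil}\End(H)$ which acts by $j$ on $\Gr^j_{\Fil}H$ lies in $\Gr^0_{\Fil}\fn$ on all of $X$. Any local lifting $t\in\Fil^0\fn$ of $\bar t$ is diagonalizable and splits $\Fil$, and $\ad\,t$ splits $\Fil$ on $\fg$ and on $\fz$.

It follows that $(\fg,\Fil)$ is \'etale locally isomorphic to a fixed split semisimple graded Lie algebra $\mathfrak h=\bigoplus \mathfrak h^j$ with the filtration $\bigoplus_{i\geq j}\mathfrak h^i$. Let $P$ and $Q$ be the opposite parabolic subgroups of $G^{\ad}$ with Lie algebras $\mathfrak h^{\geq 0}$ and $\mathfrak h^{\leq 0}$, and put $L=P\cap Q$. Because $G$ is connected, the finite \'etale torsor of outer isomorphisms from $\mathfrak h$ to $\fg$ is trivial, after enlarging $K$. So $(\fg,\Fil)$ comes from a $P$-torsor on $X$.

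\subsection{The flag bundle}
Let $\pi:\sF\to X$ be the associated bundle with fiber $G^{\ad}/Q$, of relative dimension $d$. A point over $x$ is an increasing filtration $W$ of $\fg_x$ which is conjugate to $\bigoplus_{i\leq j}\mathfrak h^i$. The line $\det W_{-1}\subset\bigwedge^d\fg_x$ defines a projective embedding of $\sF$ over $X$, with hyperplane bundle $\sO(1)$. The image is preserved by parallel transport. Hence
$$R_m=\pi_*\sO(m)$$
is a horizontal quotient of $\Sym^m(\bigwedge^d\fg)^\vee$. By the Borel--Weil theorem, $R_m$ is an \emph{irreducible} connection, and its rank is at least a positive constant times $m^d$.

Let $\sU\subset\sF$ be the open set where $W$ is opposite to $\Fil$. In each fiber it is the open orbit of $P$. Let $D=\sF-\sU$ with its reduced structure.

Choose a Borel subgroup of $P$ and a maximal torus of it contained in $L$. Let $\Delta$ be the set of simple roots which are not roots of $L$, and put
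$$\chi=\sum_{\alpha\in\Delta}\varpi_\alpha ,$$
where the $\varpi_\alpha$ are the fundamental weights. The automorphism group of the graded Lie algebra $\mathfrak h$ has identity component $L$ and permutes $\Delta$, so it fixes $\chi$. Therefore some multiple $k\chi$, $k>0$, extends to a character of this group. We take the group and the character to be defined over $\mathbb Z[1/N]$. The character attaches a line bundle $\Lambda(\mathfrak a)$ to every bundle $\mathfrak a$ of graded Lie algebras which is locally isomorphic to $\mathfrak h$. This is compatible with isomorphisms and with pull-back.

\begin{definition}\label{constant}
We put $c=\frac1k\deg\Lambda(\Gr_{\Fil}\fg)$.
\end{definition}

\begin{example}
For an abelian scheme with $w=1$ and $G=\mathrm{Sp}_{2g}$ one has $c=\deg H^{1,0}$. For the Legendre family this gives $c=1/2$, and the same value is obtained for its $g$-th fiber power, whose Hasse invariant has degree $g(p-1)/2$. For $w=3$, Hodge numbers $(1,1,1,1)$ and $G=\mathrm{Sp}_4$ one has $c=2\deg H^{3,0}+\deg H^{2,1}$.
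\end{example}

\begin{lemma}\label{divisor}
The following statements hold:
\begin{itemize}
\item[i)] $\sO_{\sF}(kD)\cong\Lambda(\Gr^W\pi^*\fg)\otimes\pi^*\Lambda(\Gr_{\Fil}\fg)^{-1}$.
\item[ii)] $c\geq0$, with equality if and only if the monodromy is finite.
\end{itemize}
\end{lemma}

\begin{proof}
Over $\sU$ the two graded Lie algebras are canonically isomorphic. This trivializes the right side of i) over $\sU$. On a fiber $G^{\ad}/Q$, the trivialization is the $P$-semi-invariant section of the homogeneous line bundle of weight $k\chi$. It is the product of the $k$-th powers of the extremal sections of weights $\varpi_\alpha$, $\alpha\in\Delta$. By Chevalley's formula the divisors of these sections are the distinct Schubert divisors, each with multiplicity one. This gives i).

The irreducible representation of $G^{\ad}$ of highest weight $k\chi$ defines a polarizable complex variation of Hodge structure with unipotent local monodromy. Its smallest Hodge subbundle is the line bundle $\Lambda(\Gr_{\Fil}\fg)$. By Griffiths' curvature formula such a bundle has nonnegative degree, and degree zero only if it is flat (see \cite{Pe}). By irreducibility, $c=0$ is therefore equivalent to $\chi=0$, that is, to $\Fil^1\fg=0$. In that case the Hodge grading lies in $\fz$, so the monodromy preserves a lattice and a positive definite form, and is finite. The converse is clear.
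\end{proof}

\subsection{Characteristic $p$}
Let $\fp$ be large. Over the Witt ring of $\overline{\mathbb F}_p$, the triple $(H,\Fil,\nabla)$ is a logarithmic strongly divisible filtered Frobenius crystal (Theorem 6.2 of \cite{Fa}). We recall what this provides; see \S\S1--2 of \cite{SXZ}.

For each local logarithmic Frobenius lifting there is a horizontal map $\Phi:F^*H\to H$. The maps for different liftings are related by the Taylor formula of $\nabla$. For a local lifting $t$ of $\bar t$ one has
$$\Phi=u\circ F^*(p^{\,t}),$$
where $u:F^*H\to H$, the divided Frobenius, is an isomorphism. Modulo $p$, the sum $V_j$ of the eigenspaces of $t'=u\,F^*(t)\,u^{-1}$ with eigenvalues $0,\dots,j$ is independent of the choices. The $V_j$ are horizontal subbundles of $H$ on $X$, and over $C$ they form the conjugate filtration. The maps $u$ induce a global isomorphism $F^*\Gr_{\Fil}H\cong\Gr^VH$, the inverse Cartier isomorphism.

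\begin{lemma}\label{cartier}
The inverse Cartier isomorphism induces isomorphisms of graded Lie algebras
$$F^*\Gr_{\Fil}\fg\cong\Gr^V\fg,\qquad F^*\Gr_{\Fil}\fz\cong\Gr^V\fz .$$
The filtration $V$ on the trivial bundle $\fz$ is constant.
\end{lemma}

\begin{proof}
Invert $p$, and let $\tau$ be a horizontal tensor. Then $\Phi(F^*\tau)$ is horizontal. By the Taylor formula it does not depend on the Frobenius lifting. So it is a global section, and it is algebraic because $X$ is proper. We obtain an injective semilinear endomorphism of each finite-dimensional space of horizontal tensors, and it is necessarily bijective. Consequently conjugation by $\Phi$ carries $F^*\fg$ onto $\fg$ and $F^*\fz$ onto $\fz$.

Since $p^{\,t}$ normalizes $\fg$ and $\fz$, the same holds for conjugation by $u$. It holds integrally as well, since $\fg$ and $\fz$ are direct summands. Reduction modulo $p$ gives the two isomorphisms. Finally, $V_j\fz$ is a subbundle of degree zero in a trivial bundle on $X$, hence is constant.
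\end{proof}

\begin{proposition}\label{section}
Let $\fp$ be large and generically ordinary. Then the filtration $V$ on $\fg$ defines a horizontal section $s:X\to\sF$ modulo $\fp$, with the following properties:
\begin{itemize}
\item[i)] The fiber over $x\in C(\overline{\mathbb F}_p)$ is ordinary if and only if $s(x)\notin D$.
\item[ii)] $\deg s^*D=(p-1)c$ and $\deg s^*\sO(1)=O(p)$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that $x$ is ordinary. Then $\Fil^j\cap V_{j-1}=0$ on $\End(H_x)$. By Lemma \ref{cartier} these two subspaces cut out subspaces of complementary dimensions in $\fg_x$, and likewise in $\fz_x$. So the filtrations are opposite on $\fg_x$ and on $\fz_x$. Since both are constant on $\fz$, they are opposite on $\fz$ at every point.

Now let $x$ be any point at which they are opposite on $\fg_x$. Then $\fn_x=\bigoplus\fn^j$ with $\fn^j=\Fil^j\cap V_j$. Let $\bar t'$ be the global section of $\Gr_0^V\fn$ corresponding to $F^*\bar t$. Let $t_x,t_x'\in\fn^0$ be the unique liftings of $\bar t$ and $\bar t'$. They split $\Fil$ and $V$ on $H_x$ respectively, and $x$ is ordinary exactly when $t_x=t_x'$. Both $\ad\,t_x$ and $\ad\,t'_x$ act by $j$ on $\fn^j$, so $t_x$ and $t'_x$ have the same component in $\fg_x$. Their components in $\fz$ represent global sections of the trivial bundles $\Gr^0_{\Fil}\fz$ and $\Gr_0^V\fz$. Hence they do not depend on $x$. They agree at an ordinary point, so they agree at $x$. Thus $x$ is ordinary if and only if the two filtrations are opposite on $\fg_x$.

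At an ordinary point, $V$ on $\fg_x$ is the increasing filtration defined by the lifting $t_x$ of $\bar t$. For large $p$, the gradings of $\fg_x$ defined by two such liftings are conjugate under $\exp(\Fil^1\fg_x)$. So $V$ is a point of $\sU$. Since $\sF$ is proper over $X$, this gives a section $s$ on all of $X$ with $s^*W=V$. It is horizontal because $V$ is. We have proved i).

By Lemma \ref{cartier},
$$s^*\Lambda(\Gr^W\pi^*\fg)=\Lambda(\Gr^V\fg)\cong F^*\Lambda(\Gr_{\Fil}\fg),$$
which has degree $pkc$. Lemma \ref{divisor} i) now gives $\deg s^*D=(p-1)c$. In the same way $s^*\sO(-1)=\det V_{-1}\fg$ has degree $p\deg(\fg/\Fil^0\fg)$.
\end{proof}

\section{The count}

It remains to show that the divisor $s^*D$ is almost reduced. If $d=0$, then $D$ is empty and $c=0$, so we assume $d\geq 1$. Fix a nonzero rational vector field $\partial$ on $X$ over $K$.

\subsection{Orders of vanishing}
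A differential equation in characteristic $p$ controls orders of vanishing only modulo $p$. The surjectivity in the next lemma removes this ambiguity.

\begin{lemma}\label{order}
Let $R$ be a vector bundle on $X$ over $K$ with an irreducible logarithmic connection, and let $\sigma$ be a nonzero rational section. There is a constant $B$ with the following property. For large $\fp$ and every horizontal surjection $\varepsilon:R\to \mathcal M$ modulo $\fp$ onto a line bundle with logarithmic connection, $\varepsilon(\sigma)$ is nonzero and $\ord_x\varepsilon(\sigma)\leq B$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $R$ and put $\sigma_j=\nabla_\partial^j\sigma$. By irreducibility, $\sigma_0,\dots,\sigma_{r-1}$ form a basis of the generic fiber. Choose an effective divisor $\Sigma$, of degree $b$, such that $R(-\Sigma)\subset\sum_{j<r}\sO_X\sigma_j$ and such that $\partial$ is a logarithmic vector field with poles bounded by $\Sigma$. Both conditions persist modulo large $\fp$.

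As $\varepsilon$ is surjective, for each $x$ there is $j<r$ with $\ord_x\varepsilon(\sigma_j)\leq b$. On the other hand $\varepsilon(\sigma_j)=\nabla_\partial^j\varepsilon(\sigma)$, and $\nabla_\partial$ lowers orders by at most $b+1$. So $B=r(b+1)$ works.
\end{proof}

Because $s$ is horizontal, the lemma applies to the evaluation maps
$$\varepsilon_m:R_m\longrightarrow s^*\sO(m).$$

\begin{corollary}\label{bounded}
The multiplicities of $s^*D$ are bounded independently of $\fp$.
\end{corollary}

\begin{proof}
The natural map $\det W_{-1}\to\pi^*\det(\fg/\Fil^0\fg)$ vanishes along $D$ and nowhere else. A rational trivialization of $\det(\fg/\Fil^0\fg)$ over $K$ turns this map into a nonzero rational section of $R_1$, and changes orders by a bounded amount. Apply Lemma \ref{order}.
\end{proof}

\subsection{Auxiliary sections}

\begin{proposition}\label{codim}
Let $Z\subset\sF$ be a closed subvariety over $K$ whose generic fiber over $X$ is empty or has dimension at most $d-2$. Then $s^{-1}(Z)$ has $o(p)$ points.
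\end{proposition}

\begin{proof}
Components of $Z$ contained in fibers contribute $O(1)$. So we may assume that $d\geq2$ and that all components dominate $X$. Let $r$ be the rank of $R_m$, and let $r'$ be the generic rank of its image under restriction to $Z$. Then $r\geq c_1m^d$ and $r'\leq c_2m^{d-2}$ for some positive constants $c_1,c_2$. So there is $c_3>0$ such that for every large $m$ one can choose an integer $M\geq c_3m^2$ with $Mr'<r$.

Consider the conditions
$$(\nabla_\partial^j\sigma)|_Z=0,\qquad 0\leq j<M,$$
on a rational section $\sigma$ of $R_m$. They are $Mr'$ linear differential equations in $r$ unknown functions, given by a matrix over the ring $\mathcal D=K(X)[\partial]$. This ring is a noetherian domain and the matrix has more columns than rows. Hence the matrix annihilates a nonzero column vector $\Theta\in\mathcal D^r$. In characteristic zero a nonzero differential operator does not annihilate all of $K(X)$. So $\sigma=\Theta(h)$ is a nonzero solution for a suitable $h\in K(X)$. Note that $\sigma$ is defined over $K$ and does not depend on $\fp$.

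Let $C'\subset C$ be a dense open set on which $\sigma$ is regular and $\partial$ generates the tangent bundle. Take $\fp$ large with respect to $\sigma$, with $p>M$. If $x\in C'$ and $s(x)\in Z$, then
$$\nabla_\partial^j\varepsilon_m(\sigma)=\varepsilon_m(\nabla_\partial^j\sigma)$$
vanishes at $x$ for all $j<M$. Therefore $\ord_x\varepsilon_m(\sigma)\geq M$. By Lemma \ref{order}, $\varepsilon_m(\sigma)$ is nonzero. Its poles are bounded by those of $\sigma$. By Proposition \ref{section} ii) it has at most $c_4mp+O_m(1)$ zeros counted with multiplicity, where $c_4$ is independent of $m$. Hence
$$\limsup_{\fp}\frac{\#s^{-1}(Z)}{p}\leq\frac{c_4m}{M}\leq\frac{c_4}{c_3m}.$$
Now let $m$ tend to infinity.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $C'\subset C$ be a dense open set on which $\partial$ generates the tangent bundle, and let $\xi$ be the horizontal lifting of $\partial$ to $\sF|_{C'}$. If $\delta$ is a local equation of $D$, the equations $\delta=\xi\delta=0$ define a closed subset of $\sF|_{C'}$. Let $Z$ be its closure in $\sF$.

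We claim that $Z$ contains no geometric component of $D$. Otherwise, since $D$ is reduced, that component would be preserved by parallel transport over the complex numbers. Its fiber would then be a divisor in $G^{\ad}/Q$ invariant under monodromy, hence under $G$. This is impossible, because $G$ acts transitively. So Proposition \ref{codim} applies to $Z$.

The section $s$ is tangent to $\xi$, so $\partial(s^*\delta)=s^*(\xi\delta)$. Thus $s^*D$ is reduced at every point of $C'$ outside $s^{-1}(Z)$. The remaining points of $X$ number $o(p)$, and by Corollary \ref{bounded} each has bounded multiplicity in $s^*D$. By Proposition \ref{section},
$$N_\fp=\deg s^*D+o(p)=c\,p+o(p).$$
The assertion on positivity is Lemma \ref{divisor} ii). \qed

\section{Applications}

\subsection{Common supersingular fibers}

\begin{proof}[Proof of Proposition \ref{two}]
The two $j$-invariants remain nonconstant modulo large $\fp$. So all large primes are generically ordinary for $E$, $E'$ and $E\times_CE'$, with $w=1$.

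The connected monodromy group of the product surjects onto both factors of $\mathrm{SL}_2\times\mathrm{SL}_2$. If it were a proper subgroup, Goursat's lemma would make the two local systems isomorphic on a finite cover of $C$. The homomorphisms between them would form a Hodge structure of rank one and weight zero, by the theorem of the fixed part. This would give an isogeny. Hence the group is the full product, and Definition \ref{constant} gives $c(E\times_CE')=c(E)+c(E')$.

The number of common supersingular points is
$$N_\fp(E)+N_\fp(E')-N_\fp(E\times_CE'),$$
which is $o(p)$ by Theorem \ref{main}.
\end{proof}

\subsection{Superspecial points}
At a superspecial point the Hodge and conjugate filtrations coincide. The auxiliary section can then be found by linear algebra, over a base of any dimension, and no ordinarity assumption is needed.

\begin{proof}[Proof of Theorem \ref{superspecial}]
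\emph{Step 1: a first bound.} Assume for the moment that $S$ is smooth and affine, and that $A$ has a full level $3$ structure. Choose a smooth projective compactification $\bar S$ which maps to a toroidal compactification of $\mathcal A_{g,3}$. By pull-back (see Chapter VI of \cite{FC}), the bundle $H=H^1_{dR}(A/S)$ and its Hodge subbundle $E$ extend to $\bar S$. Modulo large $\fp$, so does the Frobenius map
$$\phi:F^*(H/E)\longrightarrow H .$$
Over $S$ it is an isomorphism onto the conjugate subbundle $V$, and it is horizontal for the canonical connection on the source.

The superspecial locus $\Sigma\subset S(\overline{\mathbb F}_p)$ is the zero set of the Hasse--Witt map $F^*(H/E)\to H/E$. Equivalently, it is the locus where $V=E$. It is finite, because the moduli map is quasi-finite. Fix over $K$ a very ample $\sO(1)$ on $\bar S$ such that $(H/E)(1)$ and $(H/E)^\vee(1)$ are globally generated. The Hasse--Witt map then gives a linear system in $|\sO(p+1)|$ whose base locus in $S$ is $\Sigma$. B\'ezout's inequality (Example 12.3.1 of \cite{Fu}) gives $\#\Sigma=O(p^n)$.

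By stratifying and passing to covers, we see that any fixed subvariety of dimension less than $n$ contains $O(p^{n-1})$ superspecial points. So we may replace $S$ by a finite \'etale cover of a dense open subset. This justifies the assumptions just made. We may also assume that the monodromy group has connected Zariski closure $G$, and that $S$ has \'etale coordinates. For a multi-index $i$, write $\nabla^i$ for the corresponding derivative.

\emph{Step 2: the auxiliary section.} The period map of the universal cover of $S(\mathbb C)$ takes values in one orbit of $G(\mathbb R)^+$. This orbit is totally geodesic in the Siegel space, and it is open in the flag variety $G/P$, where $P$ is the stabilizer of a fiber of $E$ (see \cite{Mo}). Put $d=\dim G/P$. Then $d\geq n$, and equality would make the closure of the image of $S$ totally geodesic. So $d>n$.

Let $\ell$ be a local generator of $\det E$, and let $T_m\subset\Sym^m\bigwedge^gH$ be the subconnection on $S$ generated by $\ell^m$. Its fiber is the span of the $G$-orbit of a highest weight line whose stabilizer is $P$. Hence $T_m$ is irreducible, of rank at least a positive constant times $m^d$. By semisimplicity it has a horizontal complement. We use this to regard $T_m^\vee$ as a subconnection of $(\Sym^m\bigwedge^gH)^\vee$.

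There is $c_1>0$ such that for every large $m$ one can choose an integer $M\geq c_1m^{d/n}$ with $M^n<\operatorname{rank}T_m$. The derivatives $\nabla^j(\ell^m)$ with $|j|<M$ number at most $M^n$. So some nonzero rational section $\sigma$ of $T_m^\vee$ over $K$ annihilates all of them. Leibniz's rule and induction on $|i|$ give
$$\langle\nabla^i\sigma,\nabla^j(\ell^m)\rangle=0\qquad\text{for }|i|+|j|<M .$$
After multiplying $\sigma$ by a rational function, we may assume that it is regular on $S$. By irreducibility, finitely many of the $\nabla^i\sigma$ generate $T_m^\vee$ on a dense open set $S'\subset S$.

\emph{Step 3: its zeros modulo $\fp$.} Take $\fp$ large with respect to $\sigma$, with $p>M$. Composing $\sigma$ with $(\det\phi)^m$ gives a rational section $h$ of $(\det H/E)^{-pm}$ on $\bar S$. It is regular on $S$, and its poles are bounded in terms of $m$ alone.

Let $x\in\Sigma\cap S'$. Near $x$, let $v$ be the generator of $\det V$ obtained by applying $\det\phi$ to the Frobenius pull-back of a generator of $\det(H/E)$. It is horizontal. So $h$ is represented by the function $\langle\sigma,v^m\rangle$, whose partial derivatives are $\langle\nabla^i\sigma,v^m\rangle$. At $x$ the vector $v$ is a nonzero multiple of $\ell$. By Step 2, all derivatives of order less than $M$ vanish at $x$, so $h$ has multiplicity at least $M$ there. Some derivative does not vanish at $x$, because $\ell^m(x)$ is a nonzero vector of $T_m$ and the $\nabla^i\sigma$ generate the dual. Thus $h\neq0$ if $\Sigma\cap S'$ is nonempty, as we may assume.

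\emph{Step 4: the count.} The linear system of Step 1 has finite base locus in $S$. Hence $n-1$ general members meet $S$ in a curve which contains $\Sigma$ and has no component in the zero set of $h$. Its closure $\Gamma$ has degree $O(p^{n-1})$, with a constant independent of $m$. Counting the zeros of $h$ on the normalization of $\Gamma$ gives
$$M\cdot\#(\Sigma\cap S')\leq\bigl(c_2\,mp+O_m(1)\bigr)p^{n-1},$$
where $c_2$ is independent of $m$. By Step 1, $S-S'$ contains $O_m(p^{n-1})$ points of $\Sigma$. Therefore
$$\limsup_{\fp}\frac{\#\Sigma}{p^n}\leq\frac{c_2}{c_1}\,m^{1-d/n}.$$
Since $d>n$, the right side tends to zero as $m$ tends to infinity.
\end{proof}

\begin{corollary}
For fixed $g\geq4$ there are $o(p^{3g-3})$ superspecial smooth curves of genus $g$ over $\overline{\mathbb F}_p$. For fixed $g\geq3$ there are $o(p^{2g-1})$ superspecial hyperelliptic curves of genus $g$.
\end{corollary}

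\begin{proof}
Take for $S$ a component of the relevant moduli space with level $3$ structure. In both cases the monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. So $d=g(g+1)/2$ exceeds $\dim S$, and the preceding proof applies.
\end{proof}

\begin{thebibliography}{SXZ}

\bibitem[BM]{BM} I. Bouw, M. M\"oller, Differential equations associated with nonarithmetic Fuchsian groups, J. London Math. Soc. 81 (2010).

\bibitem[BW]{BW} I. Bouw, S. Wewers, Indigenous bundles, deformation data, and Hurwitz curves with bad reduction, Int. Math. Res. Not. (2006).

\bibitem[CP]{CP} R. Cavalieri, R. Pries, Mass formula for non-ordinary curves in one dimensional families, arXiv preprint, 2023.

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).

\bibitem[Ek]{Ek} T. Ekedahl, On supersingular curves and abelian varieties, Math. Scand. 60 (1987).

\bibitem[Fa]{Fa} G. Faltings, Crystalline cohomology and $p$-adic Galois-representations, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

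\bibitem[FC]{FC} G. Faltings, C.-L. Chai, Degeneration of abelian varieties, Springer, 1990.

\bibitem[Fu]{Fu} W. Fulton, Intersection theory, second edition, Springer, 1998.

\bibitem[HB]{HB} D. R. Heath-Brown, An estimate for Heilbronn's exponential sum, in: Analytic number theory, Vol. 2, Birkh\"auser, 1996.

\bibitem[Ig]{Ig} J. Igusa, Class number of a definite quaternion with prime discriminant, Proc. Nat. Acad. Sci. USA 44 (1958).

\bibitem[Ma]{Ma} B. Mazur, Frobenius and the Hodge filtration (estimates), Ann. of Math. 98 (1973).

\bibitem[Mo]{Mo} B. Moonen, Linearity properties of Shimura varieties I, J. Algebraic Geom. 7 (1998).

\bibitem[Og]{Og} A. Ogus, On the Hasse locus of a Calabi--Yau family, Math. Res. Lett. 8 (2001).

\bibitem[Pe]{Pe} C. Peters, A criterion for flatness of Hodge bundles over curves and geometric applications, Math. Ann. 268 (1984).

\bibitem[SXZ]{SXZ} M. Sheng, H. Xin, K. Zuo, A note on the characteristic $p$ nonabelian Hodge theory in the geometric case, arXiv preprint, 2012.

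\bibitem[St]{St} S. A. Stepanov, On the number of points of a hyperelliptic curve over a finite prime field, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).

\end{thebibliography}

\end{document}
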